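\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fer}{\mathrm{Fer}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gt}{\mathbin{\widehat\otimes}}

\begin{document}

\title{Modular flows, central charge and the periodicity of free fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Douglas and Henriques conjectured that the 576-fold periodicity of topological modular forms comes from a Morita equivalence between the conformal net of 576 free fermions and the trivial net. We disprove this: no positive power of the free fermion is Morita trivial. More generally, the central charge, as a real number, is a Morita invariant of conformal nets of finite index, and a net of nonzero central charge has no boundary with the split property. No symmetry is assumed at the boundary.
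\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

The search for geometric cocycles for topological modular forms (TMF) is guided by an analogy with real K-theory. There, the degree of a cocycle is recorded by a Clifford algebra, and 8-fold periodicity is the Morita equivalence between ${\rm Cliff}(8)$ and~$\R$. For TMF the Clifford algebra is replaced by the chiral free fermion. This paper shows that the second half of the analogy fails: free fermions have no Morita periodicity, of period 576 or any other.

The obstruction is the central charge. The difficulty is that a Morita equivalence need not respect the stress tensor, or any symmetry, at the point where the two theories meet. We therefore recover the central charge from a structure that every isomorphism of von Neumann algebras respects, namely the Connes cocycles of modular theory.

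\subsection{Prelude: Degree, anomaly and periodicity}

Berwick-Evans \cite{BE} uses supersymmetric localization on the double loop space to model elliptic cohomology over~$\C$ and to explain the modularity of the Witten genus. In his model, shifting the degree by $n$ amounts to twisting by the $n$th power of a square root of the Hodge bundle on the moduli of elliptic curves. This is the Pfaffian line of $n$ chiral fermions on a torus. The discriminant trivializes it for $n=24$, so the complex analytic theory is 24-periodic. He goes on to ask for geometric cocycles over~$\Z$, with a Bismut--Chern character valued in his model; see \cite{DaiHan} for recent work on the character.

Over $\Z$ the period is 576. In the program of Stolz and Teichner \cite{ST04,ST11}, integral information of this kind should come from locality, so the Pfaffian line must be refined to an object that can be cut down to points. Douglas and Henriques \cite{DH} take this object to be the free fermion \emph{conformal net} $\Fer(n)$, which has central charge $n/2$. Conformal nets form a 3-category whose morphisms are called \emph{defects} \cite{BDH1,BDH3,BDH4}. Two nets are \emph{Morita equivalent} if there is an invertible defect between them. Douglas and Henriques propose that degree $n$ cocycles for TMF are built from boundary conditions for $\Fer(n)$, and they make the following conjecture.

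\medskip
\noindent{\bf Periodicity conjecture} \cite{DH}. \emph{The nets $\Fer(n)$ and $\Fer(n+576)$ are Morita equivalent.}
\medskip

They prove that any period is divisible by 24. Their invariant comes from the third stable stem, so it vanishes on 24th powers and cannot decide the conjecture.

\subsection{Results 1: A chiral theory cannot be cut}

A net $\A$ assigns a von Neumann algebra $\A(I)$ to each interval $I\subset S^1$. We allow fermions and both chiralities, and write $c(\A)\in\R$ for the difference of the left and right central charges. The precise axioms are in Definition~\ref{defn:net}.

\begin{thm}\label{thm:cut}
Let $\A$ be a net with $c(\A)\ne0$. Let $I_-$ and $I_+$ be an initial and a terminal segment of an interval $I$. There is no graded tensor factorization
$$
\A(I)=N_1\gt N_2\qquad\text{with}\qquad \A(I_-)\subset N_1,\quad \A(I_+)\subset N_2 .
$$
\end{thm}

The segments $I_\pm$ may be as short as one likes, and nothing is assumed about $N_1$ and $N_2$ in the rest of~$I$. The algebra $\A(I)$ usually has many tensor factorizations. The theorem says that none of them separates the two ends.

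Such a factorization is a boundary for $\A$, i.e., an interface with the trivial net. There is a version for interfaces between two nets $\A$ and $\B$. A \emph{split interface} is a Hilbert space for a circle that carries $\A$ on one arc and $\B$ on another, with arbitrary algebras at the two junctions. It is required to satisfy Haag duality, and the two junctions must generate a spatial tensor product; see Definition~\ref{defn:interface}.

\begin{thm}\label{thm:interface}
Let $\A$ be a net and $\B$ an ungraded net of finite index. If there is a split interface between $\A$ and $\B$, then $c(\A)=c(\B)$.
\end{thm}

\subsection{Results 2: Free fermions are not periodic}

An invertible defect gives a split interface, and this leads to our main result.

\begin{thm}\label{thm:morita}
\leavevmode
\begin{enumerate}
\item A net, graded or not, that is Morita equivalent to the trivial net has central charge zero.
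\item Morita equivalent ungraded nets of finite index have the same central charge.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:fer}
The nets $\Fer(n)$, $n\in\Z$, are pairwise Morita inequivalent. In particular, the periodicity conjecture is false.
\end{cor}

Likewise, no positive power of the $E_8$ net or of the moonshine net is Morita trivial. The moonshine net has $c=24$, so it is invisible to any invariant that depends only on $c$ modulo~24.

That a gravitational anomaly should forbid boundaries is a familiar expectation in physics, with arguments given in \cite{JSY,HOW}. The idea of using the equilibrium heat current is also not ours. Kitaev \cite[Appendix~D]{Kitaev} expresses the central charge through this current, and Kapustin and Spodyneiko \cite{KS} argue that it vanishes in one-dimensional lattice systems. These arguments use a local Hamiltonian, a conservation law or an entanglement entropy at the boundary, and an abstract defect supplies none of them. For invertible lattice states, Sopenko defined a torsion index, and then a refinement by reflection positivity that conjecturally recovers the central charge \cite{Sop}. Relative modular data for the images of the vacuum under diffeomorphisms were studied by Hollands \cite{Hollands}. What we add is a form of the heat current that makes sense in a bare von Neumann algebra (Proposition~\ref{prop:current}), and a proof that any tensor factorization forces it to vanish (Proposition~\ref{prop:vanish}).

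\subsection{Towards the Picard group of conformal nets}

Our results do not decide the Stolz--Teichner conjecture, nor whether supersymmetric boundary conditions for $\Fer(n)$ represent TMF. They show that in a model based on nets, the period 576 cannot come from an equivalence between the nets that record the degree. It would have to come from a boundary condition that is invertible only up to deformation.

We also do not prove a converse to Theorem~\ref{thm:morita}. It remains open whether two holomorphic nets with the same central charge are always Morita equivalent.

\subsection*{Outline}
The heuristic behind the proof is in \S\ref{sec:physics}, which is not used later. In \S\ref{sec:ends} we attach a flow to each end of an interval and compute its Connes cocycle. In \S\ref{sec:cut} we prove Theorem~\ref{thm:cut}, and in \S\ref{sec:interfaces} Theorem~\ref{thm:interface}. Appendix~\ref{sec:defects} recalls what we need about defects and deduces Theorem~\ref{thm:morita} and Corollary~\ref{cor:fer}.

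\subsection*{Conventions}
Hilbert spaces are separable, and states, representations and conditional expectations are normal. Graded means $\Z/2$-graded. We write $N'$ for the commutant, $N^c$ for the graded commutant, $N_1\vee N_2$ for the von Neumann algebra generated, and $\gt$ for the spatial graded tensor product. Intervals in $S^1$ are open, nonempty and not dense, and $I'$ is the interior of the complement of~$I$. We write $I=I_1\cup I_2$ when $I$ is cut at a point into $I_1$ followed by~$I_2$.

\section{Motivation from physics: Heat currents and boundaries}\label{sec:physics}

A conformal field theory at temperature~1 carries a heat current $\pi c/12$. In equilibrium the current is the same at every point, and it must vanish at a boundary. So a theory with $c\ne0$ should have no boundary.

The vacuum state on $\A(I)$ is such an equilibrium state. In a suitable coordinate $I$ is the whole real line, and time evolution is the modular flow of the vacuum. Write its generator formally as
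$$
H=H_-+H_0+H_+,
$$
with $H_\pm$ supported near the two ends. The operator $H_0$ is affiliated with $\A(I)$, so deleting it changes the dynamics by an inner cocycle. The result is the modular flow of a weight
$$
\psi=\text{``}\,{\rm Tr}\big(e^{-H_--H_+}\,\cdot\,\big)\,\text{''}.
$$
The generators $H_\pm$ are not affiliated with $\A(I)$, but they define commuting flows on it. Each of these flows can only rescale~$\psi$. It turns out that they do rescale it, at the rates $\pm\pi c/12$.

Now suppose that $\A(I)=N_1\otimes N_2$ separates the ends. Then $\psi$ should be a product $\psi_1\otimes\psi_2$, and $H_-$ should generate the modular flow of $\psi_1$. A weight is invariant under its own modular flow, so the rate is zero. The proofs below carry this out with cocycles in place of weights.

\section{Conformal nets and the flows at the ends of an interval}\label{sec:ends}

\subsection{Connes cocycles}
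We use the following standard facts \cite{Connes}, \cite[Chapters VIII and IX]{Takesaki}. Faithful states $\varphi,\psi,\chi$ on a von Neumann algebra $M$ have modular flows $\sigma^\varphi,\sigma^\psi,\sigma^\chi$. The Connes cocycle $u_t=[D\psi:D\varphi]_t$ is a strongly continuous family of unitaries in $M$ with the following properties.
\begin{enumerate}
\item[(C1)] $\sigma^\psi_t=\Ad u_t\circ\sigma^\varphi_t$ and $u_{t+t'}=u_t\sigma_t^\varphi(u_{t'})$. Moreover $[D\chi:D\psi]_t[D\psi:D\varphi]_t=[D\chi:D\varphi]_t$.
\item[(C2)] For an automorphism $\alpha$ we have $\sigma_t^{\varphi\circ\alpha^{-1}}=\alpha\sigma_t^\varphi\alpha^{-1}$ and $\alpha(u_t)=[D(\psi\circ\alpha^{-1}):D(\varphi\circ\alpha^{-1})]_t$. For a unitary $a\in M$ we have $[D(\varphi\circ\Ad a^*):D\varphi]_t=a\sigma^\varphi_t(a^*)$.
\item[(C3)] $\varphi(u_t)=\int\lambda^{it}\,d\mu(\lambda)$ for a probability measure $\mu$ on $(0,\infty)$ with $\int\lambda\,d\mu=1$. (It is the spectral measure of the relative modular operator.)
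\item[(C4)] If $E\colon M\to N$ is a faithful conditional expectation and $\varphi=\varphi\circ E$, then $\sigma^\varphi$ restricts to the modular flow of $\varphi|_N$. If $N'\cap M=\C$, there is at most one conditional expectation onto~$N$.
\end{enumerate}

\subsection{Nets}
We list the properties of a conformal net that the proof uses.

\begin{defn}\label{defn:net}
A \emph{net} $\A$ of central charge $c=c(\A)\in\R$ consists of a graded Hilbert space $H_\A$, an even unit vector $\Omega$, and graded von Neumann algebras $\A(J)$ on $H_\A$, increasing in the interval~$J$. It also includes even operators $T(f)$, linear in the smooth real vector field $f$ on $S^1$ and continuous on a dense Fr\'echet subspace $\mathcal D\ni\Omega$. We require:
\begin{enumerate}
\item[(N1)] $\A(J)^c=\A(J')$, and $\A(J_1\cup J_2)=\A(J_1)\vee\A(J_2)$. The vector $\Omega$ is cyclic and separating for $\A(J)$. Unless $H_\A=\C$ (the \emph{trivial net}), $\A(J)$ is a type III factor. Its grading is outer unless $H_\A$ is purely even (an \emph{ungraded net}).
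\item[(N2)] $T(f)$ is essentially self-adjoint on $\mathcal D$. The unitaries $U_f(t)=e^{itT(f)}$ preserve $\mathcal D$, and $U_{f_1}(t_1)\cdots U_{f_k}(t_k)v$ is a smooth $\mathcal D$-valued function of $(t_1,\dots,t_k)$ for $v\in\mathcal D$.
\item[(N3)] If $f$ is supported in $J$, then $U_f(t)\in\A(J)$. If $f$ vanishes at the endpoints of $J$, then $\Ad U_f(t)$ preserves $\A(J)$, and its restriction to $\A(J)$ depends only on $f|_J$.
\item[(N4)] In a M\"obius coordinate $x$ defined on the support of $f$,
$$
\big\langle\Omega,\,i[T(f),T(g)]\,\Omega\big\rangle=-\frac{c}{24\pi}\int f'''g\,dx .
$$
\item[(N5)] The modular flow of the vacuum state $\omega=\langle\Omega,-\,\Omega\rangle$ on $\A(J)$ is $\Ad U_{\xi}(t)$. Here $\xi=-2\pi x\,\partial_x$ in a M\"obius coordinate for which $J=(0,\infty)$.
\end{enumerate}
An ungraded net $\B$ has \emph{finite index} if two further conditions hold. First, whenever $\overline{J}_0\subset J$ there is a type I factor between $\B(J_0)$ and $\B(J)$ (the \emph{split property}). Second, for $S^1$ cut into consecutive intervals $J_1,\dots,J_4$, the subfactor $\B(J_1)\vee\B(J_3)\subset(\B(J_2)\vee\B(J_4))'$ has finite index \cite{KLM}.
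\end{defn}

\begin{ex}
A strongly additive, diffeomorphism covariant chiral net of positive energy is a net in this sense. Here $T$ is the stress tensor, $\mathcal D$ is the space of smooth vectors for $L_0$, and $c$ is the Virasoro central charge. Duality and (N5) are the Bisognano--Wichmann theorem for nets \cite{BGL}; see \cite{CKL} for the graded case. For (N2) and (N4) see \cite{GW,TL,FH}. This covers the positive energy nets of \cite{BDH1}, and $\Fer(n)$ for $n>0$, with $c=n/2$ \cite{Wassermann,DH}.

Pulling a net back along a reflection of $S^1$, and reflecting the coefficient function of $f$, gives a net of central charge $-c$. This covers $\Fer(-n)$. Central charges add under tensor products.
\end{ex}

\subsection{The two end flows}\label{sec:flows}
Fix a net $\A$ and an interval $I$, and let $\xi$ be the vector field of (N5). Choose vector fields $\xi_-$ and $\xi_+$ supported in small disjoint intervals around the initial and terminal endpoints of $I$, each equal to $\xi$ near that endpoint. Let $\xi_0$ be $\xi-\xi_--\xi_+$ on $I$ and zero elsewhere. It is smooth and has compact support in~$I$. Put $\eta=\xi-\xi_0$, so that
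$$
\eta=\xi_-+\xi_+\ \text{ on } I,\qquad \eta=\xi\ \text{ on } I'.
$$

\begin{defn}
The \emph{end flows} of $\A(I)$ are $\theta_t^\pm=\Ad U_{\xi_\pm}(t)$. We also set
$$
\theta_t=\theta_t^-\theta_t^+,\qquad w_t=U_\xi(t)U_\eta(-t).
$$
\end{defn}

\begin{lem}\label{lem:flows}
The flows $\theta^\pm$ commute. The unitary $w_t$ is an even element of $\A(I)$, and
\begin{equation}\label{eq:w}
\sigma^\omega_t=\Ad w_t\circ\theta_t,\qquad w_{t+t'}=w_t\,\theta_t(w_{t'}).
\end{equation}
\end{lem}

\begin{proof}
The groups $U_{\xi_-}$ and $U_{\xi_+}$ are even and localized in disjoint intervals, so they commute. By (N2) their product is $U_{\xi_-+\xi_+}$. By (N3), $\theta_t=\Ad U_\eta(t)$ on $\A(I)$. Since $\eta=\xi$ on $I'$, (N3) also shows that the even unitary $w_t$ commutes with $\A(I')$. So it lies in $\A(I)$ by (N1). Both identities now follow from (N5) and the definition of~$w_t$.
\end{proof}

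\subsection{The heat current as a Connes cocycle}

\begin{prop}\label{prop:current}
For all $s,t\in\R$,
$$
\big[D(\omega\circ\theta^\pm_{-s}):D\omega\big]_t=\exp\Big(\mp\frac{i\pi c}{12}\,st\Big)\;\theta_s^\pm(w_t)\,w_t^* .
$$
\end{prop}

\begin{proof}
Fix a sign, and write $\alpha_s=\theta_s^\pm$, $V_s=U_{\xi_\pm}(s)$ and $\sigma=\sigma^\omega$. Put
$$
z(s,t)=[D(\omega\circ\alpha_{-s}):D\omega]_t,\qquad y(s,t)=\alpha_s(w_t)w_t^* .
$$

We first show that $z$ and $y$ differ by a bicharacter. By (C1) and (C2), $z(s,t)$ implements $\alpha_s\sigma_t\alpha_{-s}\sigma_{-t}$. By \eqref{eq:w} so does $y(s,t)$, because $\alpha_s$ commutes with $\theta_t$. As $\A(I)$ is a factor, $z=\kappa y$ for a scalar function $\kappa(s,t)$. Both $x=z$ and $x=y$ are strongly continuous in $t$ and satisfy
$$
x(s,t+t')=x(s,t)\,\sigma_t\big(x(s,t')\big),\qquad x(s+s',t)=\alpha_s\big(x(s',t)\big)\,x(s,t).
$$
For $z$ this is (C1) and (C2). For $y$ it follows from \eqref{eq:w}. Hence $\kappa(s,t)=e^{itm(s)}$ for an additive function $m\colon\R\to\R$.

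Next we determine $m$, using what is in effect the positivity of relative entropy. By (N2), the function
$$
t\longmapsto\omega\big(z(s,t)\big)=e^{itm(s)}\,\big\langle\Omega,\,V_sw_tV_s^*w_t^*\,\Omega\big\rangle
$$
is smooth. On $\mathcal D$, the derivative of $w_t$ at $t=0$ is $iT(\xi)-iT(\eta)=iT(\xi_0)$. So the derivative of this function at $t=0$ is $i(m(s)+g(s))$, where
$$
g(s)=\big\langle\Omega,\big(V_sT(\xi_0)V_s^*-T(\xi_0)\big)\Omega\big\rangle .
$$
By (C3) the same function is the characteristic function of $\log\lambda$ under a probability measure $\mu$ with $\int\lambda\,d\mu=1$. Since it is smooth, $\log\lambda$ is integrable. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
m(s)+g(s)=\int\log\lambda\,d\mu\le0\qquad\text{for all } s\in\R.
\end{equation}
The function $g$ is smooth, so the additive function $m$ is bounded above near~$0$. It is therefore linear. Equality holds in \eqref{eq:jensen} at $s=0$, so
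$$
m(s)=-g'(0)\,s,\qquad g'(0)=\big\langle\Omega,\,i[T(\xi_\pm),T(\xi_0)]\,\Omega\big\rangle .
$$

It remains to evaluate $g'(0)$. For the initial endpoint take $I=(0,\infty)$. Write $\xi_-=-f\partial_x$, where $f$ has compact support and equals $2\pi x$ near~$0$. On the support of $f$ the field $\xi_0$ is $-(2\pi x-f)\partial_x$ for $x>0$, and zero for $x\le 0$. We have
$$
\int_0^\infty f'''\,(2\pi x-f)\,dx=\Big[(2\pi x-f)f''-2\pi f'+\tfrac12(f')^2\Big]_0^\infty=2\pi^2 .
$$
So $g'(0)=-\pi c/12$ by (N4). For the terminal endpoint use the coordinate $-1/x$, in which $I=(-\infty,0)$ and $\xi=2\pi x\partial_x$. The same integrand is now integrated over $(-\infty,0)$, which gives $-2\pi^2$. So $g'(0)=\pi c/12$.
\end{proof}

\section{Tensor factorizations and the vanishing of the current}\label{sec:cut}

\subsection{A vanishing theorem}
The next statement involves no net. In \S\ref{sec:interfaces} we will need it for a subfactor $N\ne M$.

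\begin{prop}\label{prop:vanish}
Let $M$ be a graded factor with an even faithful state $\omega$, and let $\theta^1,\theta^2$ be commuting flows of grading-preserving automorphisms. Let $w_t\in M$ be a strongly continuous family of even unitaries with $w_0=1$. Suppose that for some $k\in\R$ and all $s,t$,
\begin{equation}\label{eq:hyp}
\sigma^\omega_t=\Ad w_t\circ\theta^1_t\theta^2_t,\qquad \big[D(\omega\circ\theta^1_{-s}):D\omega\big]_t=e^{ikst}\,\theta^1_s(w_t)w_t^* .
\end{equation}
Suppose also that $M$ has graded von Neumann subalgebras $N_1,N_2$ such that:
\begin{enumerate}
\item they graded commute, and $N:=N_1\vee N_2$ is naturally isomorphic to $N_1\gt N_2$;
\item $N'\cap M=\C$, and there is a faithful conditional expectation $E\colon M\to N$;
\item $\theta^1$ preserves $N_1$ and fixes $N_2$ pointwise, and $\theta^2$ preserves $N_2$ and fixes $N_1$ pointwise.
\end{enumerate}
Then $k=0$.
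\end{prop}

\begin{proof}
By uniqueness in (C4), $E$ commutes with $\theta^1$, $\theta^2$ and the grading. Choose even faithful states $\varphi_i$ on $N_i$, and put $\varphi=(\varphi_1\otimes\varphi_2)\circ E$. Then $\sigma^\varphi$ restricts to $\sigma^{\varphi_i}$ on $N_i$. Composing $E$ with the slice maps $\id\otimes\varphi_2$ and $\varphi_1\otimes\id$ gives grading-preserving conditional expectations $E_i\colon M\to N_i$.

We begin by rewriting \eqref{eq:hyp} in terms of $\varphi$. Put $u_t=w_t^*[D\omega:D\varphi]_t$. This is a strongly continuous family of even unitaries with $u_0=1$, and
\begin{equation}\label{eq:u}
\theta^1_t\theta^2_t=\Ad u_t\circ\sigma_t^\varphi .
\end{equation}
For $\alpha=\theta^1_s$, (C1), (C2) and \eqref{eq:hyp} give
\begin{align}
[D(\varphi\circ\alpha^{-1}):D\varphi]_t&=\alpha\big([D\varphi:D\omega]_t\big)\,[D(\omega\circ\alpha^{-1}):D\omega]_t\,[D\omega:D\varphi]_t\nonumber\\
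&=e^{ikst}\,\alpha(u_t^*)\,u_t .\label{eq:key}
\end{align}

Next we factor $u_t$, by the usual argument for inner automorphisms of a tensor product (compare \cite{Kallman}). Fix $t$ so small that $y_i=E_i(u_t)$ is nonzero for $i=1,2$. By \eqref{eq:u} and (3), the automorphism $\beta=\Ad u_t$ preserves each $N_i$. Applying $E_i$ to $u_tx=\beta(x)u_t$ gives
$$
y_ix=\beta(x)y_i\qquad\text{for } x\in N_i .
$$
So $y_i^*y_i$ and $y_iy_i^*$ commute with $N_i$. They are even, so they commute with the other tensor factor too, and they are scalars by (2). Hence $y_1$ and $y_2$ are multiples of even unitaries $a\in N_1$ and $b\in N_2$ that implement $\beta$ on $N_1$ and $N_2$. Then $u_t^*ab$ lies in $N'\cap M=\C$. After changing the phase of $b$ we have $u_t=ab$.

Finally we evaluate both sides of \eqref{eq:key} at $s=t$. Let $\gamma=\sigma_t^{\varphi_1}\otimes\id$, an automorphism of $N$ that preserves $\varphi_1\otimes\varphi_2$. By \eqref{eq:u} and (3), $\alpha=\theta^1_t$ restricts to $\Ad a\circ\gamma$ on~$N$. Both $\alpha$ and $\Ad a$ commute with $E$, so $\varphi\circ\alpha^{-1}=\varphi\circ\Ad a^*$ on all of~$M$. By (C2) the left side of \eqref{eq:key} is $a\sigma_t^\varphi(a^*)$. On the right side, $\alpha(b)=b$ and $b$ commutes with $N_1$, so
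$$
\alpha(u_t^*)u_t=\alpha(a^*)\,a=a\,\gamma(a^*)=a\,\sigma_t^\varphi(a^*).
$$
Therefore $e^{ikt^2}=1$ for all small $t$, and $k=0$.
\end{proof}

\subsection{Cutting an interval}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Suppose that $M=\A(I)=N_1\gt N_2$ is such a factorization. Choose $\xi_\pm$ with supports so small that $U_{\xi_\pm}(t)\in\A(I_\pm)\vee\A(I')$, which is possible by (N1) and (N3). The algebra $N_2$ graded commutes with $\A(I_-)$ and with $\A(I')$. So $\theta^-$ fixes $N_2$ pointwise, and hence preserves $N_2^c\cap M$. Similarly $\theta^+$ fixes $N_1$ and preserves $N_1^c\cap M$.

We check that $N_1^c\cap M=N_2$; the other equality is symmetric. First, $N_1\cap N_1^c=\C$. Indeed an even element of it is central in $M$, and an odd element $e$ satisfies $ee^*=-e^*e$, so it vanishes. Now let $\varphi$ and $E_i$ be as in the previous proof. Take $y\in N_1^c\cap M$ with $E_2(y)=0$. For $x_2\in N_2$, the element $E_1(yx_2)$ lies in $N_1\cap N_1^c$, so it equals the scalar $\varphi(yx_2)=\varphi(E_2(y)x_2)=0$. Thus $\varphi(yx_2x_1)=0$ for all $x_i\in N_i$, and $y=0$. Applying this to $y-E_2(y)$ for arbitrary $y\in N_1^c\cap M$ proves the equality.

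By Lemma~\ref{lem:flows} and Proposition~\ref{prop:current}, Proposition~\ref{prop:vanish} applies with $N=M$, $\theta^1=\theta^-$, $\theta^2=\theta^+$ and $k=\pi c/12$. Hence $c=0$.
\end{proof}

\section{Interfaces between two nets}\label{sec:interfaces}

\subsection{Split interfaces}
Let $\A$ be a net and $\B$ an ungraded net. Take intervals $K=K_2\cup K_0\cup K_1$ and $L=L_1\cup L_0\cup L_2$. We picture them on one circle, in the cyclic order
$$
K_2,\ K_0,\ K_1,\quad\text{junction 1},\quad L_1,\ L_0,\ L_2,\quad\text{junction 2}.
$$

\begin{defn}\label{defn:interface}
A \emph{split interface} between $\A$ and $\B$ is a nonzero graded Hilbert space $H$, purely even if $\A$ is ungraded, with graded representations of $\A(K)$ and $\B(L)$ and graded von Neumann algebras $Y_1,Y_2$. These four algebras are required to graded commute with each other. Moreover, the algebras $N_i=\A(K_i)\vee Y_i\vee\B(L_i)$ must satisfy:
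\begin{enumerate}
\item (duality) $\A(K_0)^c=N_1\vee\B(L_0)\vee N_2$;
\item (splitting) $N_1\vee N_2$ is naturally isomorphic to $N_1\gt N_2$.
\end{enumerate}
\end{defn}

\begin{ex}
The vacuum representation of a net $\B$ with the split property is a split interface between $\B$ and itself. The $Y_i$ are the algebras of the two gaps between $K$ and~$L$.
\end{ex}

\begin{rmk}
The splitting condition cannot be dropped. For any $\A$, let $\B$ be trivial and $H=H_\A$, and let $Y_1,Y_2$ be the algebras of the two halves of $K'$. Then duality holds, whatever the central charge.
\end{rmk}

\subsection{Reduction to a subfactor}
From now on $\B$ has finite index and we are given a split interface. We may assume that $\A$ and $\B$ are not both trivial.

Shrink $L$ slightly at both ends, and adjoin the algebras of the discarded pieces to $Y_1$ and~$Y_2$. By (N1) this does not change $N_1$ or $N_2$. By the split property, $\B(L)$ now lies in a type I factor that commutes with $\A(K)$. So $H$ is a representation of $\A(K)\gt\B(L)$. This algebra is a type III factor. If $\A$ is graded, so is its crossed product by the grading, since the grading is outer. Any two nonzero representations of a type III factor on separable Hilbert spaces are equivalent. We may therefore identify
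$$
H=H_\A\otimes H_\B
$$
as graded representations of $\A(K)$ and $\B(L)$. Put $I=K_0'$ and $J=L_0'$, and let
$$
M=\A(K_0)^c\cap\B(L_0)'=\A(I)\gt\B(J),\qquad N=N_1\vee N_2\subset M .
$$

\begin{lem}\label{lem:expect}
We have $N'\cap M=\C$, and there is a faithful conditional expectation $M\to N$.
\end{lem}

\begin{proof}
Put $X=\A(K_0)^c$. It is the tensor product of $\A(I)$ with the algebra of all bounded operators on $H_\B$, so it is a factor. By duality $X=N\vee\B(L_0)$. An element of $N'\cap M$ is therefore central in $X$, hence a scalar. In particular $N$ is a factor.

Now put
$$
Z=\A(K_1)\vee\A(K_2)\vee Y_1\vee Y_2,\qquad P=\B(L_1)\vee\B(L_2),\qquad \widehat P=\B(L)\cap\B(L_0)' .
$$
The algebra $Z$ commutes with $\B(L)$, and we have $N=Z\vee P$ and $X=Z\vee\B(L)$. We claim that $M=Z\vee\widehat P$. Choose a type I factor $F$ with $\B(L_0)\subset F\subset\B(L)$, and put $R=F'\cap\B(L)$. Then $\B(L)=F\otimes R$ and $X=F\otimes(R\vee Z)$. Taking relative commutants of $\B(L_0)\subset F$ gives
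$$
\widehat P=(\B(L_0)'\cap F)\otimes R,\qquad M=(\B(L_0)'\cap F)\otimes(R\vee Z),
$$
which proves the claim.

By (N1), $\widehat P=(\B(L_0)\vee\B(L'))'$ on $H_\B$, so $P\subset\widehat P$ has finite index. We use two standard facts about an inclusion of factors \cite{Kosaki,BDHavet}. It has finite index if and only if the inclusion of commutants does. It has finite index if and only if there is a conditional expectation $E$ such that $E-\lambda\,\id$ is completely positive for some $\lambda>0$.

So there is such an expectation $E\colon P'\to\widehat P'$, with commutants taken on~$H$. Since $Z\subset\widehat P'$, the map $E$ is a $Z$-bimodule map. It therefore restricts to a conditional expectation
$$
N'=P'\cap Z'\longrightarrow\widehat P'\cap Z'=M'
$$
satisfying the same inequality. Thus $M'\subset N'$ has finite index, and so does $N\subset M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interface}]
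The interval $I$ begins with $K_1$ and ends with $K_2$, while $J$ begins with $L_2$ and ends with $L_1$. Form the end flows $\theta^\pm_\A$ of $\A(I)$ and $\theta^\pm_\B$ of $\B(J)$. Choose each of the four vector fields to be supported in $K$ or $L$, close to the relevant endpoint. On $M$ put
$$
\theta^1=\theta^-_\A\otimes\theta^+_\B,\qquad \theta^2=\theta^+_\A\otimes\theta^-_\B,\qquad w_t=w_t^\A\otimes w_t^\B,\qquad \omega=\omega_\A\otimes\omega_\B .
$$
Connes cocycles are compatible with tensor products. So Lemma~\ref{lem:flows} and Proposition~\ref{prop:current} give \eqref{eq:hyp} with
$$
k=\frac{\pi}{12}\big(c(\A)-c(\B)\big).
$$

The flows $\theta^i$ are implemented by even unitaries in $\A(K)\vee\B(L)$, so they fix $Y_1$ and $Y_2$ pointwise. By (N3), $\theta^1$ preserves $\A(K_1)$ and $\B(L_1)$, and fixes $\A(K_2)$ and $\B(L_2)$ pointwise. The same holds for $\theta^2$ with the indices exchanged. This is hypothesis (3) of Proposition~\ref{prop:vanish}. Hypothesis (1) is the splitting condition, and (2) is Lemma~\ref{lem:expect}. Hence $k=0$.
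\end{proof}

\appendix

\section{Invertible defects give split interfaces}\label{sec:defects}

We recall three features of the 3-category of nets \cite{BDH3,BDH4}. Its graded version is described in \cite{DH}. In the graded case we use only composition over the trivial net, for which the three statements are part of the definitions.

\begin{enumerate}
\item[(D1)] A \emph{defect} $D$ from $\A$ to $\B$ assigns von Neumann algebras to intervals with a white initial part and a black terminal part. It agrees with $\A$ on white intervals and with $\B$ on black ones. The algebras of disjoint subintervals graded commute, and the algebra of an interval is generated by those of the two pieces obtained by cutting it away from the color change.

\item[(D2)] Let $D$ be a defect from $\A$ to $\B$, and $E$ a defect from $\B$ to $\A$. To evaluate the composite $D\circledast_\B E$ on an interval, insert a black segment $[0,1]$ at the color change. Let $D_0$ and $E_0$ be the algebras that $D$ and $E$ assign to the parts before and after the point~$\frac12$.

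If $\B$ is trivial, the composite is $D_0\gt E_0$. In general, extend each part beyond $\frac12$ by an auxiliary black interval $J_*$, and choose faithful modules $H_D,H_E$ for the extended algebras. The composite acts faithfully on the Connes fusion $H_D\boxtimes_{\B(J_*)}H_E$, is independent of the modules chosen, and contains $\B([0,1])$. If $\B$ has finite index, it equals $D_0\vee E_0$ \cite{BDH3}.

\item[(D3)] Let $F$ be a defect from $\A$ to itself. A \emph{sector} between $F$ and the identity defect is a Hilbert space with compatible actions of the algebras of arcs in a circle. We use $F$ for arcs that avoid the bottom point, with the color change at the top, and $\A$ for arcs that avoid the top point. If the sector is invertible, then the algebras of the upper and lower half circles are each other's graded commutants.
\end{enumerate}

If $D$ is invertible, there is a defect $E$ and an invertible sector between $D\circledast_\B E$ and the identity defect of~$\A$.

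\begin{prop}\label{prop:defect}
Suppose that $\B$ is trivial, or that $\A$ and $\B$ are ungraded and of finite index. An invertible defect between $\A$ and $\B$ determines a split interface.
\end{prop}

\begin{proof}
Let $H$ be an invertible sector as above. Let $K_0$ be the lower half circle, and extend it at both ends to an arc $K$ that stays away from the top point. Let $L$ be an interval inside the inserted segment $[0,1]$, and $L_0\subset L$ a small interval around~$\frac12$. The complement of $K$ and $L$ consists of two intervals, each containing one color change. Let $Y_1$ and $Y_2$ be the algebras that $D$ and $E$ assign to them.

By (D1)--(D3), the algebras $\A(K)$, $\B(L)$, $Y_1$, $Y_2$ act on $H$ and graded commute. By (D1) and (D2), the algebra of the upper half circle is $N_1\vee\B(L_0)\vee N_2$. So duality holds by (D3).

If $\B$ is trivial, splitting is immediate from (D2). Otherwise choose $H_D$ to be a module for the algebra of an interval that continues past the far end of $J_*$. Since $N_1$ stops short of the point~$\frac12$, it commutes on $H_D$ with $\B(\widetilde J)$ for some interval $\widetilde J$ containing the closure of~$J_*$. By the split property, $H_D=H_1\otimes H_2$ with $N_1$ acting on $H_1$ and $\B(J_*)$ on~$H_2$. Then
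$$
H_D\boxtimes_{\B(J_*)}H_E=H_1\otimes\big(H_2\boxtimes_{\B(J_*)}H_E\big),
$$
with $N_1$ acting on the first factor and $N_2$ on the second. So $N_1\vee N_2$ is the spatial tensor product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morita}]
Combine Proposition~\ref{prop:defect} with Theorem~\ref{thm:interface}. For part (1), note that the trivial net has finite index and central charge zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fer}]
For $n\neq0$ the net $\Fer(n)$ has central charge $n/2\ne0$. By Theorem~\ref{thm:morita}(1) it is not Morita equivalent to the trivial net $\Fer(0)$. The case $n=576$ already contradicts the conjecture. In general, $\Fer(m)$ is invertible with inverse $\Fer(-m)$ \cite{DH}. So an equivalence between $\Fer(n)$ and $\Fer(m)$ makes $\Fer(n-m)$ Morita trivial, which forces $n=m$.
\end{proof}

\end{document}
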